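\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\inv}{^{-1}}
\newcommand{\ov}{\overline}
\newcommand{\dev}{\operatorname{dev}}

\title{Combing amenable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
A nilpotent group which is not virtually abelian cannot be asynchronously
automatic, and neither can a lattice in $Sol$. We show that these known facts
are instances of one theorem about amenable groups. An amenable asynchronously
automatic group is virtually abelian, unless some subgroup of finite index
commensurates an infinite cyclic subgroup and rescales it, as happens in the
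soluble Baumslag--Solitar groups. Hence every asynchronously automatic
polycyclic-by-finite group is virtually abelian. For synchronous structures the
exception does not arise: every amenable automatic group is virtually abelian.
The same method shows that a group with a context-free combing is either
virtually abelian or of exponential growth.

Indexed languages behave differently. We confirm the suspicion of Gilman, Holt
and Rees that the straight line combing of $\Z^n$ is not indexed for $n\geq3$,
but we construct an indexed combing which stays uniformly close to it. It
follows that the Heisenberg groups and the unitriangular groups over $\Z$ are
indexed combable, and that every polycyclic-by-finite group is a subgroup of an
indexed combable one.
\end{abstract}
AMS subject classifications: 20F10, 20F65, secondary: 43A07, 68Q45

\section{Introduction}
This article is concerned with how complicated a formal language has to be if
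it is to comb a nilpotent group, a polycyclic group or, more generally, an
amenable group.

A combing provides paths in the Cayley graph from the identity to every element,
in such a way that paths with nearby endpoints can be traversed so as to stay
close together. A group is asynchronously automatic if it has a combing which is
a regular language, and automatic if in addition the paths stay close when
traversed at equal speeds \cite{ECHLPT}. Bridson and Gilman \cite{BG} proposed
replacing regular languages by larger families, and used indexed languages to
comb the fundamental groups of compact geometrisable $3$-manifolds. Gilman, Holt
and Rees \cite{GHR} took up the problem for nilpotent and polycyclic groups.

Several results say that regular languages are inadequate for such groups.
An asynchronously automatic nilpotent group is virtually abelian
\cite[Section 8.2]{ECHLPT}, and Brady \cite{Brady} proved that lattices in the
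$3$-dimensional group $Sol$ are not asynchronously automatic. More is known
under stronger hypotheses on the combing. Polycyclic subgroups of biautomatic
groups \cite{GS}, polycyclic automatic groups \cite{Harkins} and soluble
biautomatic groups \cite{Romankov} are all virtually abelian. The survey
\cite{Rees} discusses these results, together with the long-standing question of
whether soluble automatic groups are virtually abelian.

Our main result, Theorem~\ref{main}, assumes only amenability. Call an element
$g$ of infinite order \emph{dilated} if $\langle g\rangle$ is commensurated by a
subgroup of finite index, and $g^a$ is conjugate to $g^b$ for some non-zero
integers with $|a|\neq|b|$. We prove that an amenable asynchronously automatic
group either is virtually abelian or has a dilated element. The second
alternative is needed, since the Baumslag--Solitar groups $BS(1,m)$ are
asynchronously automatic \cite[Section 7.4]{ECHLPT}. It cannot occur in a
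polycyclic-by-finite group, so such a group has a regular combing exactly when
it is virtually abelian; this contains the theorems on nilpotent groups and on
$Sol$ quoted above. We prove also that every amenable automatic group is
virtually abelian, with no exception.

We then move up the language hierarchy. By \cite{BG}, a nilpotent group with a
\emph{bijective} context-free combing is virtually abelian.
Theorem~\ref{cf} removes the bijectivity hypothesis, and applies to all groups
of subexponential growth.

At the level of indexed languages our results are positive. The constructions of
\cite{GHR} rest on a combing $L_n$ of $\Z^n$ by approximations to straight
lines. Its authors began by asking for indexed combings of nilpotent groups, and
worked with real-time languages instead, in part because they expected $L_n$ not
to be indexed. We prove in Section~\ref{lines} that for $n\geq3$ it is not.
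However, we construct there another combing by approximations to straight lines
which is indexed. With it we obtain, in Section~\ref{embedding}, indexed
combings for all the nilpotent groups combed in \cite{GHR}, and an indexed
version of the embedding theorem of that paper. We do not decide whether
\emph{every} finitely generated nilpotent group is indexed combable. Nor do we
classify the amenable asynchronously automatic groups which have a dilated
element, or settle whether a polycyclic group of exponential growth can have a
context-free combing.

The proof of the main theorem owes something to the nilpotent case in
\cite{ECHLPT}, where polynomial growth prevents the word acceptor from having
two independent loops at one state. An amenable group can have exponential
growth, and then such states must exist. We use an invariant mean to show that
the words which pass through one of them, and afterwards move only in central
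directions, represent a set of measure zero. The remaining words end
periodically, and recurrence forces their periods to be virtually central.
Central loops in a word acceptor also figure in the work of Mosher \cite{Mosher}
on biautomatic groups.

\section{Definitions and notation}
Throughout, $G$ is a group with a finite inverse closed generating set $X$ and
word metric $d$. For a word $w$ over $X$ we write $l(w)$ for its length and
$\ov w$ for the element which it represents; the same notation is used for sets
of words. For $0\leq t\leq l(w)$, the \emph{vertex} $w(t)$ is the element
represented by the prefix of length $t$.

A \emph{matching} of words $w,w'$ is a sequence of pairs of integers $(t,t')$,
running from $(0,0)$ to $(l(w),l(w'))$, in which each coordinate increases by
$0$ or $1$ at each step. The words \emph{$K$-fellow-travel} if there is a
matching with $d(w(t),w'(t'))\leq K$ for all of its pairs. They do so
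\emph{synchronously} if this holds for the matching in which $t=t'$ until one of
the words is exhausted. A \emph{combing} is a language $L$ with $\ov L=G$, such
that for some $K$ any two words of $L$ which represent elements at distance at
most $1$ $K$-fellow-travel. It is \emph{synchronous} if they always do so
synchronously, and \emph{bijective} if each element has just one representative.
Apart from the values of the constants, these are the definitions of \cite{GHR}.

Matchings can be composed, and the constants then add. So two words of a combing
fellow-travel with a constant which depends only on the distance between their
endpoints, and synchronously if the combing is synchronous. Removing a common
prefix or suffix of bounded length from two words changes their (asynchronous)
fellow traveller constant by a bounded amount.

The group $G$ is \emph{amenable} if there is a finitely additive probability
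measure $\mu$, defined on all subsets of $G$, with $\mu(Eg)=\mu(E)$ for all
$E\subseteq G$ and $g\in G$. Virtually soluble groups and groups of
subexponential growth are amenable. The cosets of a normal subgroup of infinite
index have measure zero. If $N\mu(E)>1$, then among any $N$ right translates of
$E$ there are two which meet.

We assume the basic facts about regular, context-free and indexed languages
\cite{Aho,HU}. Our automata are deterministic unless we say otherwise, with a
partial transition function, and every state lies on an accepting path. The next
lemma is essentially in \cite[Sections 2.5 and 7.3]{ECHLPT}; we give a proof
which fits the definitions above.

\begin{lemma}\label{unique}
Every regular combing contains a bijective regular combing.
\end{lemma}
\begin{proof}
Take an automaton for the combing $L$. Suppose that $\ov u=\ov{u'}$, and that
$u$ and $u'$ lead from one state either to a common state or to accept states.
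They can be completed to words of $L$ by a common prefix and suffix of bounded
length, and so they fellow-travel with a uniform constant.

Call a non-empty subword of a word of $L$ \emph{null} if it represents $1$ and
the automaton is in the same state at its two ends. A null subword
fellow-travels with the empty word. So a long one repeats a pair (state, vertex)
in its interior, and contains a shorter null subword. Hence the words of $L$
without null subwords form a regular language $L_1$. Since null subwords can be
deleted, $\ov{L_1}=G$. The words of $L_1$ which represent a given element stay
in a finite subset of $G$ and never repeat a pair (state, vertex), so there are
finitely many of them. We keep the first in dictionary order.

A word of $L_1$ is discarded precisely when it has the form $pu$, with $u$
non-empty, and there is $pu'\in L_1$ such that $\ov{u'}=\ov u$ and $u'$ is empty
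or begins with an earlier letter than $u$. By the first paragraph, applied to
$L_1$, the words $u$ and $u'$ fellow-travel with a uniform constant. So a
non-deterministic automaton can guess $u'$ while reading $u$, keeping track of
$u(t)\inv u'(t')$. The discarded words therefore form a regular language.
\end{proof}

\section{Combing words which end periodically}
For $g\in G$, let $C^+(g)$ be the subgroup of those elements which commute with
some positive power of $g$. If $g$ has infinite order, let
\[ C(g)=\{x\in G : x\inv g^ax=g^b \text{ for some non-zero integers } a,b\}. \]
Neither subgroup changes when $g$ is replaced by a positive power. The map
$x\mapsto b/a$ is a homomorphism $C(g)\to\Q^*$ with kernel $C^+(g)$. Thus $g$ is
dilated if and only if $C(g)$ has finite index in $G$ and $C^+(g)$ does not.

\begin{lemma}\label{centre}
Given $g_1,\ldots,g_k\in G$, there is a normal subgroup $G_0$ of finite index in
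$G$ whose centre contains a positive power of each $g_i$ for which
$|G:C^+(g_i)|$ is finite.
\end{lemma}
\begin{proof}
If $C^+(g_i)$ has finite index then it is finitely generated, and so centralises
one positive power of $g_i$. Take for $G_0$ a normal subgroup of finite index
which lies in all such $C^+(g_i)$, and pass to further powers which lie in
$G_0$.
\end{proof}

From now on $G_0$ denotes a normal subgroup of finite index, and $Z$ its centre,
which is normal in $G$. A set of words is \emph{bounded modulo $Z$} if the
prefixes of its members represent only finitely many elements of $G/Z$.

\begin{proposition}\label{periodic}
Let $L$ be a combing of an amenable group $G$, and suppose either that $L$ is
synchronous or that $G$ has no dilated element. Let $v$ be a word, let $T$ be a
set of words which is bounded modulo $Z$, and let $E_n$ be the set of elements
represented by words of $L$ of the form $pv^ns$ with $s\in T$. If
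$\inf_n\mu(E_n)>0$, then $C^+(\ov v)$ has finite index in $G$.
\end{proposition}
\begin{proof}
This is clear if a positive power of $\ov v$ lies in $Z$. So we assume that
$\ov v$ has infinite order modulo $Z$ and, replacing $v$ by a power, that
$\ov v\in G_0$. The sets $E_n$ decrease with $n$. So, after splitting $T$ into
finitely many parts and keeping one, we may assume that $\ov T\subseteq Zh$ for
some $h\in G$, and that $\mu(E_n)\geq\delta>0$ for all $n$.

Put $C=C^+(\ov v)$ if $L$ is synchronous, and $C=C(\ov v)$ otherwise. It is
enough to show that $C$ has finite index. If not, choose
$x_1,\ldots,x_N\in G_0$ in distinct right cosets of $C$, where $N\delta>1$. For
any $n$, two of the sets $E_nh\inv x_ih$ meet. So $L$ contains words
\[ w=pv^ns,\qquad w'=p'v^ns' \qquad (s,s'\in T) \]
with $\ov{w'}=\ov w\,h\inv xh$, where $x=x_ix_j\inv\notin C$. There are finitely
many possibilities for $x$, so $w$ and $w'$ $K$-fellow-travel, with $K$
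independent of $n$. Put $g=\ov{pv^n}$ and $g'=\ov{p'v^n}$. Then
\[ g\inv g'=\ov s\,h\inv xh\,\ov{s'}\inv=xa \quad\text{for some } a\in Z. \]
We show that, if $n$ is large enough, then $x\in C$ after all.

Call the parts of $w$ and $w'$ from times $l(pv^n)$ and $l(p'v^n)$ onwards their
\emph{tails}. There is a constant $D$, independent of $n$, such that in $G/Z$
every vertex of either tail is within $D$ of both $g$ and $g'$. Choose
$k_0\geq1$ so that $\ov v^k$ has length greater than $D+K$ in $G/Z$ for all
$k\geq k_0$. For $k_0\leq k\leq n$, the vertex $g\ov v^{-k}$ of $w$ cannot then
be matched with a vertex in the tail of $w'$. The same holds with $w$ and $w'$
interchanged.

Consider the first pair $(t_0,t_0')$ of the matching with $t_0\geq l(p)$ and
$t_0'\geq l(p')$. One of these inequalities is an equality. Interchanging $w$
and $w'$ if necessary, which inverts $x$ and $a$, we may suppose that
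$t_0=l(p)$. For each $k$ with $k_0\leq k\leq n$, the time $t=l(p)+(n-k)l(v)$
occurs in a pair $(t,t')$ which is no earlier than $(t_0,t_0')$. By the last
paragraph, $l(p')\leq t'<l(p'v^n)$. Write
\[ t'=l(p')+(n-k')l(v)+r,\qquad 0\leq r<l(v). \]
Then $d(g\ov v^{-k},g'\ov v^{-k'})\leq K+l(v)$, so that
$\ov v^k\,xa\,\ov v^{-k'}$ lies in the ball of radius $K+l(v)$ about $1$. In the
synchronous case $t=t'$, since neither word is exhausted, and so $k-k'$ does not
depend on $k$.

Now take $n-k_0$ to be at least the cardinality of this ball. Two distinct
values $k_1,k_2$ of $k$ then give the same element of the ball. Since $a$
commutes with $\ov v$, we obtain
\[ x\inv\,\ov v^{\,k_1-k_2}\,x=\ov v^{\,k_1'-k_2'}. \]
Both exponents are non-zero, because $\ov v$ has infinite order, and in the
synchronous case they are equal. Thus $x\in C$, a contradiction.
\end{proof}

\section{Regular combings of amenable groups}
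In this section we prove the main result.

\begin{theorem}\label{main}
Let $G$ be a finitely generated amenable group.
\begin{description}
\item[(a)] If $G$ is asynchronously automatic, then either $G$ is virtually
abelian or $G$ has a dilated element.
\item[(b)] If $G$ is automatic, then $G$ is virtually abelian.
\end{description}
\end{theorem}
\begin{proof}
Let $L$ be a regular combing of $G$, and suppose either that $L$ is synchronous
or that $G$ has no dilated element. We must show that $G$ is virtually abelian.
By Lemma~\ref{unique} we may assume that $L$ is bijective.

Fix an automaton for $L$, and let $P_q$ be the set of words leading from the
start state to the state $q$. A \emph{loop} at $q$ is a word leading from $q$ to
$q$. Every loop is a product of \emph{first return loops}, that is, of non-empty
loops which do not visit $q$ except at their ends. Call $q$ \emph{thin} if it
has at most one first return loop, and in that case let $v_q$ be that loop, or
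the empty word if there is none.

Apply Lemma~\ref{centre} to the elements $\ov{v_q}$ to obtain $G_0$ and its
centre $Z$, and put $e=|G:G_0|$. We shall show that $Z$ has finite index in $G$.
Suppose that it does not.

Call a state $q$ \emph{central} if it is thin and a positive power of $\ov{v_q}$
lies in $Z$. Let $W$ be the set of labels of those paths in the automaton all of
whose states, except possibly the initial one, are central. Given such a path,
let $q_1$ be the state reached after its first letter, cut the path at its last
visit to $q_1$, and repeat with what is left. We see that its label has the form
\[ y_1v_{q_1}^{j_1}\,y_2v_{q_2}^{j_2}\cdots y_kv_{q_k}^{j_k}, \]
where the $y_i$ are letters and the $q_i$ are distinct central states. Since $W$
is closed under taking prefixes, it is bounded modulo $Z$. In particular
$\mu(\ov W)=0$.

A word of $L$ which is not in $W$ visits a non-central state, and we cut it at
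the last such visit. Since $\mu(\ov L)=1$, finite additivity now provides a
non-central state $q$, an element $h\in G$, and a set $T\subseteq W$ of words
which lead from $q$ to accept states without returning to $q$, such that
\[ \ov T\subseteq Zh \quad\text{and}\quad \mu(\ov{P_qT})=\delta>0. \]
Let $u$ be any loop at $q$ with $\ov u\in G_0$. Then
$P_quT\subseteq P_qT\subseteq L$. Since $\ov u$ commutes with $Z$, we have
$\ov u\,\ov s=\ov s\,h\inv\ov uh$ for every $s\in T$. Therefore
\begin{equation}\label{translate}
\ov{P_quT}=\ov{P_qT}\,h\inv\ov uh,
\quad\text{and so}\quad \mu(\ov{P_quT})=\delta.
\end{equation}

Suppose first that $q$ has two different first return loops $u_1,u_2$. Neither
is a prefix of the other, so $u=(u_1u_2)^e$ and $u'=(u_2u_1)^e$ are different
loops of the same length, which represent elements of $G_0$. The factorisation
of a word of $P_qT$ into a word of $P_q$ and a word of $T$ is unique, because it
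occurs at the last visit to $q$. Hence $P_quT$ and $P_qu'T$ are disjoint subsets
of $P_qT$. Their images in $G$ are disjoint too, since $L$ is bijective. By
(\ref{translate}) this gives $2\delta\leq\delta$, which is false.

So $q$ is thin. Put $v=v_q^e$. By (\ref{translate}),
$\mu(\ov{P_qv^nT})=\delta$ for every $n$, and Proposition~\ref{periodic} shows
that $C^+(\ov{v_q})$ has finite index in $G$. By the choice of $G_0$, a positive
power of $\ov{v_q}$ lies in $Z$. Thus $q$ is central, a contradiction.
\end{proof}

\begin{corollary}\label{polycyclic}
A polycyclic-by-finite group is asynchronously automatic if and only if it is
virtually abelian.
\end{corollary}
\begin{proof}
Finitely generated virtually abelian groups are automatic
\cite[Section 4.1]{ECHLPT}. For the converse we need only rule out dilated
elements. A polycyclic-by-finite group has a finite series of normal subgroups
in which each factor is finite or free abelian of finite rank. Suppose that $g$
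has infinite order and that $x\inv g^ax=g^b$, with $a,b\neq0$. Consider the
smallest term of the series which contains a positive power of $g$. That power
has infinite order in the corresponding factor, which is therefore some $\Z^m$.
So $b/a$ is a rational eigenvalue of the element of $GL_m(\Z)$ induced by $x$,
and must be $\pm1$.
\end{proof}

If $x\inv g^ax=g^b$ with $|b|>|a|>0$, then the identity
$g^{bm+r}=x\inv g^{am}xg^r$ shows that $g^m$ has length $O(\log m)$. So
Theorem~\ref{main} also gives the following.

\begin{corollary}
An amenable asynchronously automatic group with no exponentially distorted
infinite cyclic subgroup is virtually abelian.
\end{corollary}

\section{Context-free combings}
We now apply Proposition~\ref{periodic} to context-free languages. Here we have
no counterpart of Lemma~\ref{unique}, and we use the fellow traveller property
in its place.

\begin{theorem}\label{cf}
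A group of subexponential growth which has a context-free combing is virtually
abelian. In particular this holds for finitely generated nilpotent groups.
\end{theorem}

Let $G$ be such a group and $L$ such a combing. Take a grammar in Chomsky normal
form for the non-empty words of $L$, in which every non-terminal occurs in some
complete derivation. A \emph{pump} at a non-terminal $A$ is a pair $(u,v)$ of
words over $X$ with $A\Rightarrow^*uAv$; we call $u$ a \emph{left word} and $v$
a \emph{right word} at $A$. The pumps at $A$ form a monoid, with product
$(u,v)(u',v')=(uu',v'v)$.

A \emph{pattern} is a language $c_0v_1^*c_1\cdots v_k^*c_k$, where the $c_i$ and
$v_i$ are words. Call a set of words \emph{piecewise periodic} if there are a
constant $K$ and finitely many patterns such that each word of the set
$K$-fellow-travels with a word which lies in one of the patterns and represents
the same element. This property is preserved by finite unions, by concatenation,
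and by taking formal inverses of words.

\begin{lemma}\label{pumps}
The left words at $A$ form a piecewise periodic set, and so do the right words.
\end{lemma}
\begin{proof}
Fix words $\alpha,\beta,\omega$ over $X$ such that $\alpha A\omega$ is a
sentential form and $A\Rightarrow^*\beta$. Let $\xi=(u,v)$ and $\eta=(u',v')$ be
pumps at $A$. For large $m$, subexponential growth shows that two of the $2^m$
formal products of length $m$ in $\xi$ and $\eta$ have the same image in
$G\times G$. Delete their longest common initial segment, and place the results
in the context given by $\alpha,\beta,\omega$. We obtain two words of $L$ for
the same element, of the forms $\alpha u\cdots v\omega$ and
$\alpha u'\cdots v'\omega$. These fellow-travel. Hence there is a constant $K$
with the following property.
\begin{quote}
$(*)$ Of any two left words at $A$, one $K$-fellow-travels with a prefix of the
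other.
\end{quote}
Reading backwards from the common endpoint, we get the same property for the
inverses of the right words. So it is enough to treat left words.

If the vertices of all left words lie in a bounded set, there is nothing to
prove. Otherwise choose a left word $u_0$ with a vertex at distance more than
$2K$ from $1$. Suppose that $\ov{u_0}$ has finite order. Then the vertices of
all the powers of $u_0$ lie in a finite set, and some left word $u$ leaves its
$K$-neighbourhood. By $(*)$, every $u_0^m$ $K$-fellow-travels with a prefix of
$u$. No vertex is within $K$ of a whole copy of $u_0$, so $l(u)\geq m$ for all
$m$, which is absurd.

So $\ov{u_0}$ has infinite order. Given a left word $u$, choose $m$ so that
$\ov{u_0}^m$ is more than $K$ from every vertex of $u$. By $(*)$, the word $u$
$K$-fellow-travels with a prefix of $u_0^m$. It therefore fellow-travels, with a
uniform constant, with a word $u_0^jc$ for the same element, where
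$l(c)\leq K+l(u_0)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{cf}]
In a derivation tree with root labelled $A$, choose a node labelled $A$ which
has no proper descendant labelled $A$. The derived word is then $uyv$ or
$uw_1w_2v$, where $(u,v)$ is a pump at $A$, $y$ is a letter, and $w_1,w_2$ are
derived without using $A$. By Lemma~\ref{pumps} and induction on the number of
non-terminals used, $L$ is piecewise periodic. So $G$ has a combing $L'$ which
lies in a finite union of patterns.

The group $G$ is amenable. It has no dilated element, since an exponentially
distorted infinite cyclic subgroup forces exponential growth. Among all patterns
$\Pi=c_0v_1^*c_1\cdots v_k^*c_k$ with $\mu(\ov{L'\cap\Pi})>0$, choose one with
$k$ least, and apply Lemma~\ref{centre} to $\ov{v_1},\ldots,\ov{v_k}$.

Suppose that some $\ov{v_i}$ has no positive power in $Z$, and take the largest
such $i$. Then $T=c_iv_{i+1}^*\cdots v_k^*c_k$ is bounded modulo $Z$. For any
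$n$, the words of $\Pi$ in which the exponent of $v_i$ is less than $n$ lie in
finitely many patterns with $k-1$ stars. Those of them which are in $L'$
therefore represent a set of measure zero. So Proposition~\ref{periodic} applies
to $L'$, $v_i$ and $T$, and shows that $C^+(\ov{v_i})$ has finite index. This
contradicts the choice of $G_0$.

Hence every $\ov{v_i}$ has a positive power in $Z$, and $\ov\Pi$ lies in
finitely many cosets of $Z$. As $\mu(\ov\Pi)>0$, the abelian subgroup $Z$ has
finite index.
\end{proof}

\section{An indexed combing of $\Z^n$ by straight lines}\label{lines}
Let $a_1,\ldots,a_n$ be the standard generators of $\Z^n$, let $|\cdot|$ be the
$\ell^1$-norm on $\R^n$, and let $\N=\{0,1,2,\ldots\}$. The word of $L_n$ for
$p\in\N^n$ is obtained by letting $t$ increase through $(0,1]$ and recording
$a_i$ whenever $tp_i$ is a positive integer, with ties broken in decreasing
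order of $i$. The other orthants are treated by changing signs
\cite[Section 3]{GHR}. It is proved in \cite{BG} that $L_2$ is indexed.

\begin{proposition}
For $n\geq3$ the language $L_n$ is not indexed.
\end{proposition}
\begin{proof}
We use Gilman's shrinking lemma \cite{Gilman}: for each indexed language there
is a constant $k$ such that every word in it of length at least $k$ is a product
of at most $k$ non-empty factors, any one of which is included in a proper
subproduct lying in the language.

Write $a,b,c$ for $a_1,a_2,a_3$. Let $L$ consist of the words of $L_n$ over
$\{a,b,c\}$ which have a prefix in $a^*ba^2c$, and in which the number of $a$'s
between any two successive $b$'s is even. If $L_n$ is indexed then so is $L$,
being its intersection with a regular language.

Let $w\in L$ represent $(p_1,p_2,p_3)$. The prefix shows that $1\leq p_3<p_2$,
and that the interval $[p_1/p_2,p_1/p_3)$ contains just two integers. So
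$p_1/p_2^2<3$. The number of $a$'s between successive $b$'s is always
$\lfloor p_1/p_2\rfloor$ or $\lceil p_1/p_2\rceil$. Being even, it is constant
along $w$. We call it the \emph{gap} of $w$; it is at most $3p_2$.

For even $q\geq4$, the word for $(q^2,q,q-1)$ lies in $L$ and has gap $q$. Take
such a $q>3k$, and a shortest word of $L$ with gap $q$. It contains more than
$k$ letters $b$, so one of its factors contains two of them. A proper subproduct
in $L$ which includes this factor is a shorter word with gap $q$, a
contradiction.
\end{proof}

We shall replace $L_n$ by a language built from substitutions. A set of
endomorphisms of a finitely generated free monoid is \emph{rational} if it can
be obtained from finite sets by unions, composition and generation of
submonoids. A language is \emph{EDT0L} if it has the form $\{f(s):f\in R\}$ for
a letter $s$ and a rational set $R$; see \cite{Asveld}. Such a language is
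indexed: a grammar can push the factors of $f$ onto its stack, and then apply
them as it pops them. By working with fresh letters and renaming them at the
end, we can arrange that all members of $R$ fix any given finite set of letters
other than $s$. Finite unions and concatenations of EDT0L languages are EDT0L.

\begin{theorem}\label{straight}
For each $n$ there are a constant $K$ and an EDT0L language $M_n$ of geodesic
words, with $\ov{M_n}=\Z^n$, such that
\[ \Bigl|\,w(t)-\frac{t}{l(w)}\,\ov w\,\Bigr|\leq K \]
for all non-empty $w\in M_n$ and all $t$ with $0\leq t\leq l(w)$.
\end{theorem}

The rest of this section is taken up with the proof. The case $n=2$ comes from
continued fractions in \cite{BG}. Our substitutions resemble steps of the
Jacobi--Perron algorithm, with partial quotients spelt out by the language of
one dimension lower. We precede them by a Dirichlet approximation, which makes
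their contraction uniform.

\subsection{Construction of the language}
Call a word \emph{positive} if it is a word over $\Sigma=\{a_1,\ldots,a_n\}$.
For such a word $w$, let $\dev(w)$ be the greatest distance from a vertex of $w$
to the segment $[0,\ov w]$. Clearly $\dev(wr)\leq\dev(w)+l(r)$. If $w$ is
non-empty and $w(t)=\tau\ov w+z$ with $\tau\in\R$, then adding coordinates gives
$|t-\tau l(w)|\leq|z|$, and so
\begin{equation}\label{sync}
\Bigl|\,w(t)-\frac{t}{l(w)}\,\ov w\,\Bigr|\leq2|z|.
\end{equation}
It is therefore enough to construct an EDT0L language $M_n^+$ of positive words
which maps onto $\N^n$ and on which $\dev$ is bounded; $M_n$ is then the union
of its images under changes of sign. We assume by induction that we have $M_i^+$
for $1\leq i<n$.

\begin{lemma}\label{dirichlet}
For $0<\epsilon<1$ there is an integer $Q$ with the following property. For each
non-zero $v\in\R_{\geq0}^n$ there are $c\in\N^n$ and $\lambda>0$, with
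$2\leq|c|\leq Q$, such that $v-\lambda c$ is non-negative, has smaller support
than $v$, and satisfies $|v-\lambda c|\leq\epsilon\lambda$.
\end{lemma}
\begin{proof}
By homogeneity we may work in the simplex $|v|=1$. Let $u$ be a point of the
simplex, with least positive coordinate $\rho$. By Dirichlet's theorem there are
arbitrarily large $t$, and $c\in\N^n$, with $|tu_i-c_i|<\epsilon\rho/4$ for all
$i$. We may assume that $|c|\geq2$. Put $t'=t+\epsilon/2$. Then $c_i=0$ when
$u_i=0$, and $t'u_i>c_i$ otherwise; also $t'-|c|<\epsilon$. So, for all $v$ in a
neighbourhood of $u$ in the simplex, $v-c/t'$ is non-negative and has norm less
than $\epsilon/t'$. For such $v$, take the largest $\lambda$ for which
$v-\lambda c$ is non-negative. Then $\lambda\geq1/t'$, and the required
properties hold. By compactness, finitely many vectors $c$ suffice.
\end{proof}

Put $N=8\,n!$, and let $Q$ be given by Lemma~\ref{dirichlet} for
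$\epsilon=1/(2N+2n)$. Introduce new letters $b_1,\ldots,b_n$, and put
$B_i=\{b_1,\ldots,b_i\}$. For $1\leq i\leq n$, a \emph{substitution of stage
$i$} is a homomorphism $\psi_i:(\Sigma\cup B_i)^*\to(\Sigma\cup B_{i-1})^*$
which fixes $\Sigma$ and has the form
\[ \psi_i(b_\alpha)=\gamma_i\,W_i\,\delta_{i\alpha}\qquad(1\leq\alpha\leq i), \]
where
\begin{itemize}
\item $\gamma_i$ is a positive word with $1\leq l(\gamma_i)\leq Q$;
\item $W_i$ is a word of $M_{i-1}^+$, written in the letters $B_{i-1}$, followed
by any $Nl(\gamma_i)$ letters of $B_{i-1}$;
\item each $\delta_{i\alpha}$ is a word over $B_{i-1}$ with no repeated letter.
\end{itemize}
For $i=1$ the words $W_1$ and $\delta_{11}$ are empty. Let $\Phi$ be the set of
all endomorphisms
\[ \phi=\psi_1\circ\cdots\circ\psi_j\circ\iota_j\qquad(1\leq j\leq n) \]
of $\Sigma^*$, where $\psi_i$ has stage $i$ and
$\iota_j(a_\alpha)=b_{\min(\alpha,j)}$. We define $M_n^+$ to be the smallest
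language which contains the empty word, and contains $\phi(w)r$ whenever
$w\in M_n^+$, $\phi\in\Phi$, and $r$ is a positive word with $l(r)\leq nQ$.

This language is EDT0L. Indeed, a substitution of stage $i\geq2$ is one of
finitely many maps $b_\alpha\mapsto\gamma_i\,s\,\delta_{i\alpha}$, followed by a
map which replaces the new letter $s$ by a word from an EDT0L language depending
only on $\gamma_i$. So $\Phi$ is induced by a rational set of endomorphisms over
a larger alphabet, all of which we may suppose to fix a marker $\#$. We obtain
$M_n^+$ by starting with $\#$, repeatedly applying one of these endomorphisms
followed by a map $\#\mapsto r\#$, and finally erasing $\#$.

\subsection{The words are almost straight}
Given $\phi\in\Phi$, call the positive word
$\psi_1\cdots\psi_i(b_\alpha)$ a \emph{block of stage $i$}, and let
$\beta_{i\alpha}\in\N^n$ be the vector which it represents. By the inductive
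hypothesis there is a constant $D$ which bounds $\dev(W_i\delta_{i\alpha})$,
computed in $\R^{i-1}$, for all substitutions.

\begin{lemma}\label{contract}
For every $\phi\in\Phi$ and every positive word $w$,
\[ \dev(\phi(w))\leq\tfrac12\dev(w)+2n(Q+D+1). \]
\end{lemma}
\begin{proof}
We may assume that $w$ is non-empty. Let $\|z\|$ denote the distance from $z$ to
the line spanned by $\ov{\phi(w)}$. This is a seminorm on $\R^n$, with
$\|z\|\leq|z|$.

Let $N_i$ be the number of letters from $B_i$ in the word
$\psi_{i+1}\cdots\psi_j\iota_j(w)$, and let $m_i$ be the average of
$\beta_{i\alpha}$ over these letters $b_\alpha$. Then $m_j=\ov{\phi(w)}/l(w)$,
so $\|m_j\|=0$. For $i\geq2$ we have
\[ m_i=\ov{\gamma_i}+\frac{N_{i-1}}{N_i}\,m_{i-1},\qquad
\frac{N_{i-1}}{N_i}\geq l(W_i)\geq Nl(\gamma_i). \]
Thus $\|m_{i-1}\|\leq(\|m_i\|+l(\gamma_i))/(Nl(\gamma_i))$, and downward
induction gives $\|m_i\|\leq2/N$ for all $i$.

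Put $\theta_i=\max_\alpha\|\beta_{i\alpha}\|$, so that
$\theta_1=\|m_1\|\leq2/N$. For $i\geq2$, the difference of any two of the
vectors $\beta_{i\alpha}$ is a combination of the $i-1$ vectors of stage $i-1$,
with coefficients $0$ or $\pm1$. Hence $\theta_i\leq2/N+(i-1)\theta_{i-1}$, and
upward induction gives $\theta_i\leq2\,i!/N\leq1/4$.

A prefix of a block of stage $i$ is either a prefix of $\gamma_i$, or consists
of $\gamma_i$, the image of a prefix $y$ of $V=W_i\delta_{i\alpha}$, and a
prefix of a block of stage $i-1$. In the second case write $\ov y=\tau\ov V+z$
in $\R^{i-1}$, with $0\leq\tau\leq1$ and $|z|\leq D$. The first two pieces then
together represent
\[ (1-\tau)\ov{\gamma_i}+\tau\beta_{i\alpha}+\sum_\kappa z_\kappa\beta_{i-1,\kappa}, \]
which has seminorm at most $Q+1+D$. So every prefix of a block represents a
vector of seminorm at most $n(Q+D+1)$.

Finally, a prefix of $\phi(w)$ consists of $\phi(y)$, for a prefix $y$ of $w$,
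followed by a prefix of a block. Writing $\ov y=\tau\ov w+z$ with
$|z|\leq\dev(w)$, we get $\|\ov{\phi(y)}\|\leq\theta_j|z|\leq\dev(w)/4$. The
lemma now follows from (\ref{sync}).
\end{proof}

By induction on the construction of its words, $\dev$ is at most
$4n(Q+D+1)+2nQ$ on $M_n^+$.

\subsection{Every vector is represented}
We show that each $v\in\N^n$ lies in $\ov{M_n^+}$, by induction on $|v|$. If
$|v|\leq nQ$, we take $w$ to be empty in the definition of $M_n^+$. So suppose
that $|v|>nQ$.

Repeated application of Lemma~\ref{dirichlet} expresses $v$ as a sum of at most
$n$ terms $\lambda_ic_i$, where $c_i\in\N^n$, $2\leq|c_i|\leq Q$ and
$\lambda_i|c_i|\leq\epsilon\lambda_{i-1}$ for $i\geq2$. The $\lambda_i$
decrease, and $\lambda_1\geq1$. Let $j$ be the last index with
$\lambda_j\geq1$, and put $\ell_i=\lfloor\lambda_i\rfloor$. Then
\[ v=\ell_1c_1+\cdots+\ell_jc_j+\ov r \]
for a positive word $r$ with $l(r)\leq nQ$, and
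\begin{equation}\label{gaps}
\ell_{i-1}\geq\lambda_{i-1}/2\geq(N+n)\,|c_i|\,\ell_i\qquad(2\leq i\leq j).
\end{equation}

Choose positive words $\gamma_i$ for the $c_i$. We construct substitutions
$\psi_i$, and vectors $\nu_i\in\N^i$ with $|\nu_i|=\ell_i$, such that
\begin{equation}\label{sum}
\sum_\alpha\nu_{i\alpha}\beta_{i\alpha}=\ell_1c_1+\cdots+\ell_ic_i.
\end{equation}
Start with $\nu_1=(\ell_1)$. Given $\nu_{i-1}$, write $\nu_{i-1}=\ell_ik+\rho$,
where $k,\rho\in\N^{i-1}$ and every coordinate of $\rho$ is less than $\ell_i$.
By (\ref{gaps}), $|k|\geq N|c_i|$, so we can choose $W_i$ to represent $k$. The
sets $\{b_\kappa:\rho_\kappa\geq t\}$, for $1\leq t\leq\ell_i$, are nested
subsets of $B_{i-1}$, and so at most $i$ of them are distinct. Choose the words
$\delta_{i\alpha}$ to spell out these distinct sets, and let $\nu_{i\alpha}$ be
the number of values of $t$ which give the $\alpha$-th set. If there are fewer
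than $i$ sets, take the remaining $\delta_{i\alpha}$ to be empty, with
$\nu_{i\alpha}=0$. Then
$\sum_\alpha\nu_{i\alpha}\ov{W_i\delta_{i\alpha}}=\ell_ik+\rho=\nu_{i-1}$, and
(\ref{sum}) follows.

Now $|\nu_j|=\ell_j\leq\ell_1\leq|v|/2$, so by induction some $w\in M_n^+$
represents $(\nu_j,0,\ldots,0)$. For $\phi=\psi_1\circ\cdots\circ\psi_j\circ\iota_j$,
the word $\phi(w)r$ lies in $M_n^+$ and represents $v$. This finishes the proof
of Theorem~\ref{straight}. \qed

\section{Embedding in indexed combable groups}\label{embedding}
With $M_n$ in place of $L_n$, the constructions of \cite{GHR} produce indexed
languages. The argument for split extensions is due to Bridson \cite{Bridson},
and we recall it.

\begin{proposition}\label{closure}
If $H$ has an indexed combing, then so does every split extension
$\Z^n\rtimes H$, and so does every group which contains $H$ as a subgroup of
finite index.
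\end{proposition}
\begin{proof}
Let $L$ be an indexed combing of $H$ over $X$. For the split extension we use
the indexed language $LM_n$. Suppose that $\ov{u'w'}=\ov{uw}\,y$, where
$u,u'\in L$, $w,w'\in M_n$, and $y$ is a generator or $1$. If $y\in\Z^n$, then
$\ov{u'}=\ov u$ and $|\ov{w'}-\ov w|\leq1$. If $y\in X$, then $\ov{u'}=\ov uy$
and $\ov{w'}=y\inv\ov wy$. In either case $u$ and $u'$ fellow-travel.

Match $w$ and $w'$ by traversing equal proportions of their lengths, up to
rounding. By Theorem~\ref{straight}, matched vertices $z,z'$ lie within a
bounded distance of $\tau\ov w$ and $\tau\ov{w'}$, for a common $\tau\in[0,1]$.
In the first case $|z-z'|$ is bounded. In the second, conjugation by $y$ is
linear, so $z'$ is within a bounded distance of $y\inv zy$, and $\ov{u'}z'$ is
within a bounded distance of $\ov uzy$. So $LM_n$ is a combing.

If $H$ has finite index in $G$, add a right transversal $T$ and its inverses to
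the generators, and use $LT$. If $\ov{ut}$ and $\ov{u't'}$ are at distance at
most $1$, then $\ov u\inv\ov{u'}$ lies in a fixed finite subset of $H$. So $ut$
and $u't'$ fellow-travel.
\end{proof}

\begin{corollary}\label{towers}
A group is indexed combable if it has a subgroup of finite index of the form
$\Z^{n_1}\rtimes(\Z^{n_2}\rtimes(\cdots\rtimes\Z^{n_r})\cdots)$. In particular,
the following groups are indexed combable: the integral Heisenberg groups, the
unitriangular groups $U_n(\Z)$, the free nilpotent groups of class $2$ and
finite rank, and the finitely generated nilpotent groups of class $2$ which have
a cyclic commutator subgroup or can be generated by three elements.
\end{corollary}
\begin{proof}
The first statement follows by induction from Proposition~\ref{closure}. The
required decompositions of the listed groups are found in
\cite[Sections 4 and 6]{GHR}.
\end{proof}

Both $M_n$ and $L_n$ consist of geodesics, so replacing one by the other does
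not alter the length of any combing word. The polynomial bounds on length
functions proved in \cite{GHR} therefore hold for these combings too.

\begin{theorem}
Every polycyclic-by-finite group is a subgroup of a polycyclic-by-finite group
which has an indexed combing.
\end{theorem}
\begin{proof}
As shown in \cite[Section 7]{GHR}, the given group embeds in a wreath product
$T_n(\mathcal O)\wr S_m$, where $T_n(\mathcal O)$ is the group of invertible
upper triangular matrices over the ring of integers of a number field. The units
of $\mathcal O$ have a free abelian subgroup of finite rank and finite index.
Let $T'$ be the subgroup of $T_n(\mathcal O)$ with diagonal entries in that
subgroup. Splitting off the entries above the diagonal one column at a time,
from the right, displays $T'$ as an iterated split extension of finitely
generated free abelian groups. The same is then true of its $m$-th direct power,
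which has finite index in the wreath product. Now apply
Corollary~\ref{towers}.
\end{proof}

By Corollary~\ref{polycyclic}, the larger group in this theorem cannot be taken
to have a regular combing unless the given group is virtually abelian.

\end{document}
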